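\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{rmk}[Th]{Remark}

\title{The mobility edge in the eigenvector fluctuations of L\'evy matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $[u_{ij}]$ be the eigenvector matrix of a L\'evy matrix of index $\al\in(0,2)$, with eigenvalues $\lam_j$. Benaych-Georges and Guionnet proved that
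$$C^n_{s,\lam}=\frac1{\sqrt n}\sum_{i\le ns,\ \lam_j\le\lam}\Big(u_{ij}^2-\frac1n\Big)$$
converges to a Gaussian process, and raised the question of its relation to localization. We prove that this process has a transition at the mobility edge, and we find the exponent governing eigenvector correlations on each side. In the delocalized phase its paths are $C^\infty$ in $\lam$, and the quantum return probability decays as a stretched exponential with exponent exactly $\al/2$. In the localized phase it is locally Brownian, and the total overlap of distinct eigenvectors with eigenvalues within $\omega$ of each other is $\omega^{1-\kappa+o(1)}$. The exponent $\kappa\in(\al,1)$ depends on the energy and is determined by a $2\times2$ matrix. This is the power law form of Mott's law that has been predicted for tree-like graphs.
\end{abstract}

\maketitle

\section{Introduction}

The eigenvectors of a Wigner matrix with light tails are delocalized at all energies. Symmetric matrices with independent entries in the domain of attraction of an $\al$-stable law, called L\'evy matrices, behave differently. According to Cizeau and Bouchaud \cite{CB} and to Tarquini, Biroli and Tarzia \cite{TBT}, for $\al<1$ they have a \emph{mobility edge}, an energy which separates delocalized eigenvectors from localized ones. Their limit spectral law was found in \cite{BAG,BDG}, and their local limit, an operator on a random weighted tree, in \cite{BCC}. Bordenave and Guionnet \cite{BoG1,BoG2} proved the first localization and delocalization estimates. Complete delocalization and GOE statistics were obtained in \cite{ALY} for $\al>1$, and at small energy for almost every $\al<1$; see \cite{ALM} for the law of the eigenvector entries. Aggarwal, Bordenave and Lopatto \cite{ABL} then located the transition for the limit operator. They showed that the imaginary part of its resolvent survives on the real axis where an explicit function $\lam(E,\al)$ exceeds one, and vanishes on the unbounded components of $\{\lam(E,\al)<1\}$.

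Much less is known about the correlations between eigenvectors at \emph{different} energies, which govern the quantum dynamics. The physics literature makes two predictions for closely related models. For delocalized states of the L\'evy--Rosenzweig--Porter model, the return probability should decay like $\exp(-ct^{\al/2})$ \cite{Mon,LT}. For localized states, correlations should come from Mott's resonant pairs of distant eigenvectors. On $\mathbb Z^d$ these pairs give logarithmic factors (see \cite{KLM} for a rigorous upper bound on the conductivity). On random regular graphs, Tikhonov and Mirlin \cite{TM} predicted instead a power of the energy difference, with an exponent that varies through the localized phase; see also \cite{RTV}. We know of no published proof of either law for L\'evy matrices. The dynamical results of \cite{ADK} concern another regime, that of Erd\H{o}s--R\'enyi graphs of diverging degree.

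In this article we prove both laws for L\'evy matrices. Our starting point is the central limit theorem of Benaych-Georges and Guionnet \cite{BG}. Write the matrix as $A=U\operatorname{diag}(\lam_1,\dots,\lam_n)U^*$ with $U=[u_{ij}]$ orthogonal. They proved that
\begin{equation}\label{defC}
C^n_{s,\lam}:=\frac1{\sqrt n}\sum_{i\le ns}\ \sum_{j\,:\,\lam_j\le\lam}\Big(u_{ij}^2-\frac1n\Big)\qquad(0\le s\le1,\ \lam\in\R)
\end{equation}
is bounded in $L^4$ and converges in law to a continuous centered Gaussian process $C_{s,\lam}$. They also asked whether its covariance reflects localization. They doubted that it does, because the covariance is nonzero even for $\al>1$. We show that the phase can be read from the regularity of the process: it is smooth at delocalized energies and Brownian at localized ones. The two laws above give the precise degree of smoothness in the first case, and the correction to Brownian scaling in the second.

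Let us describe the proofs, which take place on the limit tree. In the delocalized phase, the derivative in the energy of the resolvent recursion is an averaging operator multiplied by a random phase. A conservation law for the current shows that this phase forces cancellations, uniformly up to the real axis. We then solve a truncated recursion in a full complex neighborhood of the energy. The truncation respects hyperbolic discs, and for this reason it is active only with stretched exponentially small probability. This gives an almost analytic continuation of the resolvent, hence bounds on all its derivatives. An almost isolated edge shows that these bounds are sharp.

In the localized phase, homogeneous harmonic test functions reduce the fractional moments of the resolvent to a $2\times2$ matrix. A deterministic lemma transfers the spectral mass of a small window from one generation of the tree to the next with almost no loss, and gives the upper bound in Mott's law. For the lower bound we construct resonant pairs along long paths.

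Several ingredients come from earlier work. Hyperbolic geometry was applied to resolvents on trees in \cite{FHS}. The weight in our conservation law is analogous to the invariant density of the harmonic flow in \cite{LPP}. The link between almost analytic extensions and Gevrey classes is due to Dyn'kin \cite{Dyn}. Fractional moments go back to \cite{AM}, our criterion for point spectrum is of Simon--Wolff type \cite{SW}, and the reduction to a $2\times2$ matrix at real energies appears in \cite{TBT,ABL}.

\medskip
\noindent{\bf Organization of the paper.} Section \ref{sec:main} contains the statements. In Section \ref{sec:thm} we deduce Theorem \ref{main} from Propositions \ref{deloc} and \ref{loc}, whose proofs occupy Sections \ref{sec:deloc} and \ref{sec:loc}. Section \ref{sec:phases} proves Proposition \ref{phases}. The Appendix collects facts on stable laws and two deterministic lemmas.

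\medskip
\noindent{\bf Notations.} Throughout,
$$\beta:=\al/2,\qquad \gamma:=(1-\beta)/\beta,\qquad\text{so that}\quad 1+\gamma=1/\beta .$$
The open upper half plane is $\C^+$, and powers are principal. Intervals have nonempty interior. The positive constants $c,C$ may change from line to line. A function $f$ is of \emph{Gevrey class} $2/\al$ on an open set if it is $C^\infty$ and, on each compact subset, $|f^{(m)}|\le C^{m+1}m^{2m/\al}$ for all $m\ge0$.

\section{Main results}\label{sec:main}

\begin{Def}
A \emph{L\'evy matrix} of index $\al\in(0,2)$ is a real symmetric $n\times n$ matrix $A=[x_{ij}/a_n]$ such that the $(x_{ij})_{i\le j}$ are i.i.d., $\p(|x_{ij}|\ge u)$ is regularly varying with index $-\al$, the ratio $\p(x_{ij}\ge u)/\p(|x_{ij}|\ge u)$ has a limit as $u\to\infty$, and $a_n=\inf\{u:\p(|x_{ij}|\ge u)\le1/n\}$.
\end{Def}

We recall the local limit from \cite{BCC}. In the \emph{Poisson weighted infinite tree} $\cT$, the edges from a vertex to its children carry the points $\xi_1,\xi_2,\dots$ of a Poisson process of intensity $\beta\xi^{-\beta-1}\ud\xi$ on $(0,\infty)$, independently for all vertices. The operator with entry $\sqrt\xi$ on each edge of weight $\xi$ is almost surely essentially self-adjoint on finitely supported vectors. Let $\mu$ be its spectral measure at the root. Then
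\begin{equation}\label{locconv}
\mu_{n,i}:=\sum_j u_{ij}^2\,\delta_{\lam_j}\longrightarrow\mu\ \text{ in law},\qquad \mu_n:=\frac1n\sum_j\delta_{\lam_j}\longrightarrow\E\mu\ \text{ in probability}.
\end{equation}
Let $\cT_k$ be the subtree of the $k$th child of the root, and give the index $k$ to objects attached to $\cT_k$. The function $G(z):=\int(\lam-z)^{-1}\mu(\ud\lam)$ satisfies, on $\C^+$,
\begin{equation}\label{rec}
G=-\frac1\zeta,\qquad \zeta(z):=z+\sum_k\xi_kG_k(z)=z+\int\frac{\nu(\ud e)}{e-z},\qquad \nu:=\sum_k\xi_k\mu_k .
\end{equation}

For $\al<1$, define $b_\pm(z)\ge0$ by
$$\E(-iG(z))^\al=b_+(z)e^{-i\pi\al/2}+b_-(z)e^{i\pi\al/2}.$$
By Lemma \ref{bdry}, these functions are determined by a scalar fixed point equation and extend continuously to $\R$, with $b_++b_->0$. For $\beta<r<1-\beta$, let $\Lambda(z,r)$ be the Perron eigenvalue of
\begin{equation}\label{defM}
M(z,r):=\beta\begin{pmatrix}b_+B_0& b_-B_1+b_+B_2\\ b_+B_1+b_-B_2& b_-B_0\end{pmatrix},
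\end{equation}
where $B_0=B(r-\beta,1-r-\beta)$, $B_1=B(r-\beta,\al)$ and $B_2=B(1-r-\beta,\al)$ are values of Euler's beta function.

\begin{Def}
Put $y(z):=\E(\Im G(z))^\beta$. The \emph{delocalized phase} and, for $\al<1$, the \emph{localized phase} are
$$\cD:=\{E\in\R:\ \limsup_{z\to E}y(z)>0\},\qquad \cL:=\{E\in\R:\ \Lambda(E,1/2)<1\}.$$
\end{Def}

The function $\Lambda(z,\cdot)$ is log-convex, because the entries of $M$ are, and it tends to infinity at both ends of its domain. It is symmetric about $1/2$, because $r\mapsto1-r$ transposes $M$. Hence for $E\in\cL$ there is a unique number $\kappa(E)$ such that
\begin{equation}\label{defkappa}
\kappa(E)\in(\al,1),\qquad \Lambda(E,\kappa(E)/2)=1 .
\end{equation}
It is continuous in $E$. Moreover $\Lambda(E,r)<1$ for $\kappa(E)/2<r<1-\kappa(E)/2$, and $\partial_r\Lambda(E,\kappa(E)/2)<0$.

The two phases cover all energies except the critical ones.

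\begin{propo}\label{phases}
The set $\cD$ is open and contains $0$. If $\al\ge1$, then $\cD=\R$. If $\al<1$, then $\cL$ is open, is disjoint from $\cD$ and contains all $E$ with $|E|$ large, and every $E\notin\cD\cup\cL$ satisfies $\Lambda(E,1/2)=1$.
\end{propo}

The last assertion is the delocalization theorem of \cite{ABL}. For $\al<1$ close to $0$ or to $1$, that paper also provides a single energy $E_{\rm mob}$ with $\{|E|<E_{\rm mob}\}\subset\cD$ and $\{|E|>E_{\rm mob}\}\subset\cL$. These results are not used in the proof of our theorem.

We measure eigenvector correlations in two ways. For a continuous compactly supported function $f$, the mean \emph{return probability} in the energy window $f$ is
$$R_f(t):=\lim_{n\to\infty}\E\big|(f(A)e^{-itA})_{11}\big|^2=\E\Big|\int f(\lam)e^{-it\lam}\mu(\ud\lam)\Big|^2 .$$
For a compact interval $I$ and $0<\omega<1$, the mean \emph{overlap} is
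$$Q^n_I(\omega):=\frac1n\,\E\sum_{j,k}\one_{\lam_j\in I}\,\one_{\omega^2<|\lam_j-\lam_k|\le\omega}\sum_{i=1}^n u_{ij}^2u_{ik}^2 .$$
The cutoff $\omega^2$ removes the diagonal, and any power of $\omega$ with exponent larger than one would do.

\begin{Th}\label{main}
Fix $s\in(0,1)$.

{\rm 1. Delocalized phase.} Let $0<\al<2$. Almost surely, $\lam\mapsto C_{s,\lam}$ is of Gevrey class $2/\al$ on $\cD$. If $f$ is of Gevrey class $2/\al$, has compact support in $\cD$ and equals $1$ on some interval, then there are $c,C>0$ such that for all $t\ge1$,
\begin{equation}\label{stretched}
R_f(t)\le Ce^{-ct^{\al/2}}\qquad\text{and}\qquad\int_t^\infty R_f(t')\,\ud t'\ge e^{-Ct^{\al/2}}.
\end{equation}

{\rm 2. Localized phase.} Let $0<\al<1$. There is a locally bounded function $J$ on $\cL$, positive almost everywhere, with the following properties. For almost every $E\in\cL$, the finite marginals of
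$$\big(\eta^{-1/2}(C_{s,E+\eta x}-C_{s,E})\big)_{x\in\R}$$
converge as $\eta\downarrow0$ to those of a Brownian motion of variance $s(1-s)J(E)$. On any compact interval $I\subset\cL$, the quadratic variation of $C_{s,\cdot}$ is $s(1-s)\int_IJ$. Finally, with $\kappa_I:=\max_I\kappa$, we have as $\omega\downarrow0$
\begin{equation}\label{mott}
\liminf_{n\to\infty}Q^n_I(\omega)=\omega^{1-\kappa_I+o(1)},\qquad\limsup_{n\to\infty}Q^n_I(\omega)=\omega^{1-\kappa_I+o(1)},
\end{equation}
\begin{equation}\label{second}
\int_I\Var(C_{s,E+\omega}-C_{s,E})\,\ud E=s(1-s)\,\omega\int_IJ\ +\ \omega^{2-\kappa_I+o(1)} .
\end{equation}
\end{Th}

\begin{rmk}
Formula \eqref{mott} is the integrated form of an overlap density $\omega^{-\kappa(E)}$. By \eqref{defkappa}, $\kappa(E)\to1$ at the boundary of $\cL$, as predicted in \cite{TM} for random regular graphs. By Lemma \ref{bdry}, $\kappa(E)\to\al$ as $|E|\to\infty$.
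\end{rmk}

\begin{rmk}
Windows $f$ as in the theorem exist because $2/\al>1$. In all statements $n$ tends to infinity first. The theorem does not treat the energies outside $\cD\cup\cL$, and it does not identify the constant in front of $t^{\al/2}$.
\end{rmk}

The theorem rests on the following two propositions about the tree.

\begin{propo}\label{deloc}
The set $\cD$ is open. For each compact interval $I\subset\cD$ there are $C,\eta_0>0$ such that
\begin{equation}\label{gevup}
\E|G^{(m)}(E+i\eta)|^2\le C^{m+1}m^{2m/\beta}\qquad(m\ge0,\ E\in I,\ 0<\eta\le\eta_0).
\end{equation}
If $0\notin I$, there are $c>0$ and a sequence $\eta_m>0$ such that for large $m$,
\begin{equation}\label{gevlow}
\E|G^{(m)}(E+i\eta_m)|^2\ge c^{m}m^{2m/\beta}\qquad(E\in I).
\end{equation}
\end{propo}

\begin{propo}\label{loc}
Let $\al<1$. Then $\cL\cap\cD=\emptyset$, and $\mu$ is almost surely purely atomic on $\cL$. For each compact interval $I\subset\cL$, as $\omega\downarrow0$,
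$$Q_I(\omega):=\E\int_I\mu\{\lam':0<|\lam'-\lam|\le\omega\}\,\mu(\ud\lam)=\omega^{1-\kappa_I+o(1)} .$$
\end{propo}

\section{Proof of Theorem \ref{main}}\label{sec:thm}

We first compute the covariance by polarizing the variance computation of \cite[Section 5]{BG}. Let $X_i=(\mu_{n,i}-\mu_n)(-\infty,\lam]$, and define $X_i'$ likewise with $\lam'$. The pairs $(X_i,X_i')$ are exchangeable and sum to zero, so $\E X_1X_2'=-\E X_1X_1'/(n-1)$. For $\ell=\lfloor ns\rfloor$, this gives
$$\E\, C^n_{s,\lam}C^n_{s,\lam'}=\frac{\ell(n-\ell)}{n(n-1)}\,\E X_1X_1' .$$
The measure $\E\mu$ has a continuous density by Lemma \ref{bdry}. Hence \eqref{locconv} and the $L^4$ bound on \eqref{defC} yield
\begin{equation}\label{cov}
\E\, C_{s,\lam}C_{s,\lam'}=s(1-s)\Cov\big(\mu(-\infty,\lam],\,\mu(-\infty,\lam']\big).
\end{equation}

\subsection*{The delocalized phase}
Let $I\subset\cD$ be a compact interval. By \eqref{gevup} at order $m+1$, the family $G^{(m)}(\cdot+i\eta)$ is Cauchy in $L^2(\p\otimes\ud E|_I)$ as $\eta\downarrow0$. By Stieltjes inversion, $\mu$ has a $C^\infty$ density $\varrho$ on $\cD$, and
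\begin{equation}\label{rho}
\E\int_I|\varrho^{(m)}|^2\le C^{m+1}m^{2m/\beta}.
\end{equation}
Let $Z$ be the centered Gaussian function on $I$ with the covariance of $\sqrt{s(1-s)}\,\varrho$. It also satisfies \eqref{rho}. By the Markov inequality, the Borel--Cantelli lemma and the Sobolev inequality, $Z$ is almost surely of Gevrey class $1/\beta=2/\al$. By \eqref{cov}, the increments of $C_{s,\cdot}$ on $I$ have the law of those of a primitive of $Z$. This proves the first assertion.

By the Leibniz rule, $f\varrho$ satisfies \eqref{rho} too. Integrating by parts $m$ times gives $R_f(t)\le C(Cm^{1/\beta}/t)^{2m}$. Taking $m$ equal to a small multiple of $t^\beta$ proves the upper bound in \eqref{stretched}.

For the lower bound, choose a compact interval $I\not\ni0$ in the interior of $\{f=1\}$. Set
$$G_f(z):=\int\frac{f(\lam)\mu(\ud\lam)}{\lam-z}=i\int_0^\infty e^{itz}\int f(\lam)e^{-it\lam}\mu(\ud\lam)\,\ud t .$$
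For $\Re z\in I$ we have $|(G-G_f)^{(m)}(z)|\le C^{m+1}m!$. Since $\beta<1$, \eqref{gevlow} therefore holds for $G_f$ as well. Plancherel's formula and the upper bound just proved give respectively, for large $m$,
$$\int_0^\infty t^{2m}R_f(t)\,\ud t\ge c^mm^{2m/\beta},\qquad \int_0^\infty t^{4m}R_f(t)\,\ud t\le C^mm^{4m/\beta}.$$
As $R_f$ is bounded, the range $t\le c'm^{1/\beta}$ contributes less than $\frac12c^mm^{2m/\beta}$ to the first integral if $c'$ is small. The Cauchy--Schwarz inequality then gives $\int_{c'm^{1/\beta}}^\infty R_f\ge e^{-Cm}$, which is the lower bound in \eqref{stretched}.

\subsection*{The localized phase}
Let $J$ be the density of the measure $\E[\mu(\{\lam\})\mu(\ud\lam)]\le\E\mu$. By Proposition \ref{loc}, this measure is equivalent to $\E\mu$ on $\cL$. The density of $\E\mu$ is positive there by Lemma \ref{real}, so $J>0$ almost everywhere on $\cL$.

Let $J_\delta$ be the density of $\E[\mu[\lam-\delta,\lam+\delta]\,\mu(\ud\lam)]$. Then $J_{1/k}\downarrow J$ almost everywhere, and for any interval $I'$ of length at most $\delta$,
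\begin{equation}\label{sandwich}
\int_{I'}J\le\E\,\mu(I')^2\le\int_{I'}J_\delta .
\end{equation}
Also $(\E\mu(I'))^2=O(|I'|^2)$ locally. By \eqref{cov} and the Lebesgue differentiation theorem, for almost every $E$ and all $x,x'$,
$$\eta^{-1}\Var(C_{s,E+\eta x}-C_{s,E+\eta x'})\longrightarrow s(1-s)J(E)|x-x'| .$$
This proves the Brownian limit.

Next, let $\Delta_j$ be the increments of $C_{s,\cdot}$ along a partition $(I_j)$ of $I$ with mesh tending to zero. By \eqref{sandwich}, $\E\sum_j\Delta_j^2\to s(1-s)\int_IJ$. By \eqref{cov}, $|\E\Delta_j\Delta_k|\le\E\mu(I_j)$ and $\sum_{j,k}|\E\Delta_j\Delta_k|\le2$. So $\Var\sum_j\Delta_j^2=2\sum_{j,k}(\E\Delta_j\Delta_k)^2\to0$, which identifies the quadratic variation as a limit in $L^2$.

The number $Q^n_I(\omega)$ is the mass of $\{\lam\in I,\ \omega^2<|\lam-\lam'|\le\omega\}$ for $\E[\mu_{n,1}\otimes\mu_{n,1}]$, and this measure converges weakly to $\E[\mu\otimes\mu]$. Hence the limit points of $Q^n_I(\omega)$ lie between $Q_I(\omega/2)-Q_I(\omega^2)$ and $Q_I(\omega)$, and \eqref{mott} follows from Proposition \ref{loc}. Finally, since $\E\mu$ has a locally bounded density, Fubini's theorem gives
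\begin{align*}
\int_I\Var\mu(E,E+\omega]\,\ud E&=\E\iint\one_{\lam\in I}\,(\omega-|\lam-\lam'|)_+\,\mu(\ud\lam)\mu(\ud\lam')+O(\omega^2)\\
&=\omega\int_IJ+\int_0^\omega Q_I(\omega')\,\ud\omega'+O(\omega^2).
\end{align*}
This proves \eqref{second}.\qed

\section{Proof of Proposition \ref{deloc}}\label{sec:deloc}

Fix $\delta,R>0$ and $z=E+i\eta\in\C^+$ with $|z|\le R$ and $y:=y(z)\ge\delta$. In Sections \ref{tilt} to \ref{almost}, constants depend only on $\al,\delta,R$ and on the exponent $q$ when there is one. In particular they do not depend on $\eta$. Note that $y\le C$ by Lemma \ref{bdry}.

\subsection{An averaging operator}\label{tilt}
Put $X=\Im G(z)$, $Y=\Im\zeta(z)$ and $\theta=\arg G(z)\in(0,\pi)$, so that
$$X=Y|G|^2\le|G|\le1/Y,\qquad\sin\theta=Y|G| .$$
Let $\p_*:=y^{-1}X^\beta\,\p$, a probability measure on trees, and let $\|\cdot\|_q$ be the norm of $L^q:=L^q(\p_*)$.

Put $x_k=\xi_kX_k$, so that $Y=\eta+\sum_kx_k$. By the mapping theorem, under $\p$ the pairs $(x_k,\cT_k)$ form a Poisson process of intensity $y\beta x^{-\beta-1}\ud x\otimes\p_*$. We label the children so that $x_1>x_2>\cdots$. Then, under $\p$, the $\cT_k$ are i.i.d.\ with law $\p_*$ and independent of $(x_k)$. For a function $a$ of the tree, write $a_k=a(\cT_k)$ and define
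$$Pa:=\sum_k\frac{x_k}{Y}\,a_k .$$
The density of $\p_*$ is at most $Y^{-\beta}/\delta$, a function of $(x_k)$ alone, and $1/Y$ has bounded moments of all orders by \eqref{stable}. With Jensen's inequality, this gives for $q\ge1$
\begin{equation}\label{basic}
\|1/Y\|_q\le C,\qquad\|Pa\|_q\le C\|a\|_q,\qquad\E_*(\sin\theta)^{-2\beta}=y^{-1}\E Y^{-\beta}\le C .
\end{equation}
Under $\p$ the variables $|\zeta|$, $1/Y$ and $1/x_2$ are tight, uniformly in $z$, and hence so is $1/X$. Therefore, even when $z$ varies, convergence to zero in $\p_*$-probability implies convergence to zero in $\p$-probability.

\begin{lem}\label{tail}
There are $C_0,c_0>0$ such that for any function $b\ge0$ of the tree, any $\eps\ge0$ and any positive $t\ge4\|b\|_1$,
$$\p_*\Big(\frac\eps Y+Pb>t\Big)\le C_0e^{-c_0(t/\eps)^{1/\gamma}}+C_0\int_1^\infty\p_*(b>tu)(u-1)^{\beta-1}\ud u ,$$
where the first term is zero if $\eps=0$.
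\end{lem}

\begin{proof}
Let $Z_+=\sum_kx_k(b_k-t)_+$ and $Z_-=\sum_kx_k\one_{b_k\le t/2}\le Y$. Under $\p$ they are independent. With $S$ as in \eqref{stable}, they have the laws of $(y\,\E_*(b-t)_+^\beta)^{1/\beta}S$ and $(y\,\p_*(b\le t/2))^{1/\beta}S$, and $\p_*(b\le t/2)\ge1/2$. The event in the statement implies $\eps+Z_+>tZ_-/2$. So its $\p_*$-probability is at most
$$\delta^{-1}\E\big[Z_-^{-\beta}(\one_{Z_-<4\eps/t}+\one_{Z_+>tZ_-/4})\big]\le Ce^{-c(t/\eps)^{1/\gamma}}+Ct^{-\beta}\,\E_*(b-t)_+^\beta,$$
by \eqref{stable}. The last term is a multiple of the integral in the statement.
\end{proof}

Fix $q_0\ge4$ so large that
\begin{equation}\label{q0}
C_0\int_1^\infty u^{-q_0}(u-1)^{\beta-1}\ud u\le\frac12 .
\end{equation}
Integrating the lemma, with $\eps=0$, against $qt^{q-1}\ud t$ gives a Doeblin--Fortet inequality:
\begin{equation}\label{DF}
\|Pb\|_q\le4\|b\|_1+2^{-1/q}\|b\|_q\qquad(q\ge q_0).
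\end{equation}

\subsection{The linearized recursion}
The next lemma expresses the conservation of the current.

\begin{lem}\label{current}
There is a function $W$ of the tree, with $c(\sin\theta)^{1-\beta}\le W\le C(\sin\theta)^{-\beta}$, such that $\E_*[W\,Pb]\le\E_*[Wb]$ for all $b\ge0$.
\end{lem}

\begin{proof}
Let $G^{[j]}$ and $X^{[j]}$ refer to the tree $\cT\setminus\cT_j$. Since $G=G^{[j]}/(1-\xi_jG_jG^{[j]})$,
$$\tau_j:=|G|^2x_j(Y-x_j)=\frac{\xi_jX_jX^{[j]}}{|1-\xi_jG_jG^{[j]}|^2},$$
which is symmetric in $\cT_j$ and $\cT\setminus\cT_j$. Moreover
$$\sum_j\tau_j\,(Pb)(\cT\setminus\cT_j)=\sum_{j\ne k}|G|^2x_jx_kb_k\le\sum_k\tau_kb_k .$$
Take expectations and apply the Mecke formula \eqref{mecke} to both sides. This gives the required inequality for the function $W$ defined by
$$X^\beta W=\beta\int_0^\infty\E'\frac{\xi XX'}{|1-\xi GG'|^2}\,\xi^{-\beta-1}\ud\xi,$$
where primes refer to an independent tree. The substitution $u=\xi|GG'|$ shows that
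$$W=\beta y\,\E_*'\Big[(\sin\theta\sin\theta')^{1-\beta}\int_0^\infty\frac{u^{-\beta}\,\ud u}{(1-u)^2+4u\sin^2\frac{\theta+\theta'}2}\Big].$$
The last integral lies between $c$ and $C/\sin\frac{\theta+\theta'}2\le2C/\sin\theta$. Also $\E_*(\sin\theta)^{1-\beta}\ge c$ by \eqref{basic}. The bounds on $W$ follow.
\end{proof}

\begin{lem}\label{invert}
For $q\ge q_0$, the operator $1-e^{2i\theta}P$ is invertible on $L^q$, and its inverse has norm at most $C$.
\end{lem}

\begin{proof}
By the method of continuity, it is enough to prove that $\|a\|_q\le C\|f\|_q$ whenever $a\in L^q$, $h\in[0,1]$ and $f=a-he^{2i\theta}Pa$. By \eqref{DF}, $\|a\|_q\le C(\|f\|_q+\|a\|_1)$. So if the estimate fails, there is a sequence of triples $(z,h,a)$ with
$$\|a\|_1=1,\qquad\|a\|_q\le C,\qquad\|f\|_q\to0 .$$
All limits below are along this sequence.

We have $|a|\le|f|+|Pa|$, and $\|W\|_2\le C$ by \eqref{basic}. Lemma \ref{current} gives
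$$\E_*\big[W(P|a|-|Pa|)\big]\le\E_*[W|f|]\to0 .$$
Since $1/W$ is tight, the nonnegative variable $P|a|-|Pa|$ tends to zero in probability under $\p_*$, hence under $\p$. It is at least $(x_2/Y)\,d(a_1,a_2)$, where $d(u,v):=|u|+|v|-|u+v|$. So $d(a_1,a_2)\to0$ in probability, and in mean by uniform integrability.

Under $\p$, the variables $a_1,a_2$ are independent and have the $\p_*$-law of $a$. Also $\p_*(|a|\ge1/2)\ge c$. Hence there are numbers $a_0$ with $|a_0|\ge1/2$ and $\E_*d(a,a_0)\to0$. After multiplying $a$ by a constant of modulus one, we may assume $a_0>0$. Then $d(a,a_0)\ge(|a|-\Re a)/(1+2|a|)$, so $a-|a|\to0$ in probability and in $L^1$.

The equation for $a$ now gives $|a|-he^{2i\theta}P|a|\to0$ in $L^1$. The distance from $|a|$ to the ray $e^{2i\theta}\R_+$ is at least $|a|\sin\theta$, so $|a|\sin\theta\to0$ in $L^1$. Since $1/\sin\theta$ is tight and $a$ is uniformly integrable, $\|a\|_1\to0$. This is a contradiction.
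\end{proof}

\subsection{An almost analytic continuation}\label{almost}
For $|w|<\eta$, the normalized increments $a=(G(z+w)-G(z))/X$ and $\sigma=(\zeta(z+w)-\zeta(z))/Y$ satisfy, by \eqref{rec},
\begin{equation}\label{true}
\sigma=\frac wY+Pa,\qquad a=e^{2i\theta}\frac{\sigma}{1-YG\sigma},
\end{equation}
where $G=G(z)$ and $|YG|\le1$. The map $i+\sigma\mapsto i+a$ is an automorphism of $\C^+$ fixing $i$, so it preserves the hyperbolic discs centered at $i$. In the variable $\sigma$, these are the Euclidean discs with diameters $[-it/(1+t),it]$, $t\ge0$. We now modify \eqref{true} for large $\sigma$ in a way that respects these discs.

\medskip\noindent\emph{The truncation.} Let $\rho\in(0,1/4)$ be a small constant. Let $\ell(t)=t/(1+t)$ on $[0,\rho]$, and continue $\ell$ by its tangent beyond $\rho$. Then $\ell$ is concave and $1-2\rho\le\ell'\le1$. Let $g(\sigma)$ be the least $t$ such that $\sigma$ lies in the closed disc with diameter $[-i\ell(t),it]$. Sums and inclusions of discs centered on the imaginary axis can be read on their diameters. Hence $g$ is convex, and
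\begin{equation}\label{gauge}
|\sigma|\le g(\sigma)\le\frac{|\sigma|}{1-2\rho},\qquad g(\sigma+\sigma')\le g(\sigma)+2|\sigma'| .
\end{equation}
Let $\chi:\C\to[0,1]$ be smooth, equal to $1$ for $|\sigma|\le\rho/4$ and to $0$ for $|\sigma|\ge\rho/2$, with $|\nabla\chi|\le C/\rho$. Define
$$F(\sigma):=\chi(\sigma)\frac{\sigma}{1-YG\sigma}+(1-\chi(\sigma))(1-2\rho)\sigma .$$
The map $F-\mathrm{id}$ is $C\rho$-Lipschitz, with an absolute constant $C$. Moreover
\begin{equation}\label{nonexp}
g(e^{2i\theta}F(\sigma))\le g(\sigma).
\end{equation}
Indeed, on the support of $\chi$ we have $g(\sigma)\le\rho$, so the map $\sigma\mapsto a$ of \eqref{true} does not increase $g$ there. The map $\sigma\mapsto e^{2i\theta}(1-2\rho)\sigma$ never increases $g$, by \eqref{gauge}. Convexity of $g$ gives \eqref{nonexp}.

For $w\in\C$, consider the system
\begin{equation}\label{trunc}
\sigma=\frac wY+Pa,\qquad a=e^{2i\theta}F(\sigma).
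\end{equation}
It is equivalent to
$$a=(1-e^{2i\theta}P)^{-1}e^{2i\theta}\Big[\frac wY+(F-\mathrm{id})\Big(\frac wY+Pa\Big)\Big].$$
By Lemma \ref{invert}, we can fix $\rho$ so that the right side is a contraction of ratio $1/2$ on $L^{q_0}$ and on $L^{2q_0}$. So \eqref{trunc} has a unique solution $(a(w),\sigma(w))$. It vanishes at $w=0$ and is $C$-Lipschitz in $w$, with values in $L^{2q_0}$.

For $|w|\le c\eta$, the Schwarz--Pick lemma applied to $\zeta$ shows that the true increment $\sigma$ has modulus at most $\rho/4$. The true increments then solve \eqref{trunc}, and uniqueness gives
\begin{equation}\label{agree}
a(w)=\frac{G(z+w)-G(z)}X\qquad(|w|\le c\eta).
\end{equation}

\medskip\noindent\emph{The truncation is rarely active.} Fix $w\ne0$ and put $b=g(a(w))$. By \eqref{gauge}, \eqref{nonexp} and convexity,
$$b\le g(\sigma(w))\le\frac{2|w|}Y+Pb,\qquad\|b\|_1\le C|w| .$$
Let $\tau(t)=\p_*(2|w|/Y+Pb>t)$. For $\eps>0$, let $V(t)=\exp(-c_0(t/2|w|)^{1/\gamma})+\eps t^{-q_0}$. If $t_1$ is a large constant multiple of $|w|$, then for $t\ge t_1$ Lemma \ref{tail} applies, and $V(tu)\le u^{-q_0}V(t)$ for all $u\ge1$.

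The number $K=\sup_{t\ge t_1}\tau(t)/V(t)$ is finite by the Markov inequality. Since $\p_*(b>t)\le\tau(t)$, Lemma \ref{tail} and \eqref{q0} give $K\le C_0+K/2$. Letting $\eps\to0$ and taking $t=\rho/4$, we obtain
\begin{equation}\label{rare}
\p_*(|\sigma(w)|>\rho/4)\le C\exp(-c|w|^{-1/\gamma})
\end{equation}
for small $|w|$, and hence for all $w$ after enlarging $C$.

\medskip\noindent\emph{Bounds on the derivatives.} A Lipschitz map from $\C$ to the reflexive space $L^{2q_0}$ is differentiable almost everywhere. At a point of differentiability, the chain rule applies to \eqref{trunc} by dominated convergence, and gives
$$(1-e^{2i\theta}P)\,\bar\partial a=e^{2i\theta}\Big[(\partial F(\sigma)-1)\,P\bar\partial a+\bar\partial F(\sigma)\,\overline{\partial\sigma}\Big].$$
Invert the operator on the left. The first term on the right is absorbed, by the choice of $\rho$. In the second, $\bar\partial F$ is bounded and vanishes for $|\sigma|\le\rho/4$, while $\|\partial\sigma\|_{2q_0}\le C$. By \eqref{rare} and H\"older's inequality,
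$$\|\bar\partial a(w)\|_{q_0}\le C\exp(-c|w|^{-1/\gamma}).$$
By \eqref{agree} and the Cauchy--Pompeiu formula, for $m\ge1$,
$$\frac{G^{(m)}(z)}{m!\,X}=\frac1{2\pi i}\oint_{|w|=1}\frac{a(w)}{w^{m+1}}\,\ud w-\frac1\pi\int_{|w|\le1}\frac{\bar\partial a(w)}{w^{m+1}}\,\ud^2w .$$
Since $\sup_{u>0}u^{-m}\exp(-cu^{-1/\gamma})\le(Cm)^{\gamma m}$, the right side has $L^{q_0}$ norm at most $C^mm^{\gamma m}$. Now $q_0\ge4$ and $X\le1/Y$, so
\begin{equation}\label{apriori}
\E|G^{(m)}(z)|^2=y\,\E_*\big[X^{2-\beta}|G^{(m)}(z)/X|^2\big]\le C^{m+1}m^{2m/\beta}.
\end{equation}
The bound also holds for $m=0$, since $|G|\le1/Y$.

We have $|y(z)-y(z')|\le(\E|G(z)-G(z')|^2)^{\beta/2}$. By \eqref{apriori} with $m=1$, this is at most $C|z-z'|^\beta$ if the segment $[z,z']$ stays in $\{y\ge\delta\}$ and in the disc of radius $R$. By continuity of $y$ on $\C^+$, there is thus $r_0>0$, depending only on $\al,\delta,R$, such that $y(z_0)\ge2\delta$ and $|z_0|\le R-1$ imply $y\ge\delta$ on $\{z\in\C^+:|z-z_0|\le r_0\}$.

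Given $E\in\cD$, choose $\delta$ small, $R$ large, and such a $z_0$ within $r_0/2$ of $E$. Then $y\ge\delta$ on a half disc centered at $E$. So $\cD$ is open, and \eqref{gevup} follows from \eqref{apriori} by compactness.

\subsection{The lower bound}
Let $I\subset\cD\setminus\{0\}$ be a compact interval and $C_1=2+1/\min_I|E|$. For large $m$, put $\eps=\eta_m=m^{-\gamma}/K$ and $z=E+i\eps$, with $E\in I$. By \eqref{gevup}, if the constant $K$ is large enough, then
$$N:=\sum_{j=0}^m\frac{|G^{(j)}(z)|}{j!}(10C_1\eps)^j\qquad\text{satisfies}\qquad\E N\le C .$$
So $\sum_k\xi_kN_k$ has the law of a bounded multiple of $S$. By \eqref{stable}, it is at most $\eps$ with probability at least $e^{-Cm}$.

Consider the following event. Exactly one child of the root has a weight $\xi$ with $|\xi-E^2|\le\eps$; the sum of $\xi_kN_k$ over the other children is at most $\eps$; and so is the corresponding sum over the children of that child. This event has probability at least $c\eps e^{-2Cm}$. On it, two steps of \eqref{rec} show that $G(z+w)$ has the same Taylor coefficients up to order $m$ as
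$$\widehat G(w):=-\frac{z+w+\Sigma_1(w)}{(z+w+\Sigma_0(w))(z+w+\Sigma_1(w))-\xi}.$$
Here $\Sigma_0,\Sigma_1$ are the Taylor polynomials of degree $m$ of the two sums $\sum_k\xi_kG_k(z+w)$. They are bounded by $\eps$ on the disc $|w|\le10C_1\eps$.

On this disc, for large $m$, the numerator is $E+O(\eps)$ and the denominator is $2E(w+u(w))$, with $u$ analytic and $|u|\le C_1\eps$. By Rouch\'e's theorem, $\widehat G$ has a single pole $w_0$ in the disc, and $0<|w_0|\le C_1\eps$. Cauchy's estimate gives $|u'(w_0)|\le1/9$, so the residue has modulus at least $1/3$. On the boundary circle $|\widehat G|\le1/(C_1\eps)$. By the residue theorem,
$$\frac{|G^{(m)}(z)|}{m!}\ge\Big(\frac13-10^{-m}\Big)(C_1\eps)^{-m-1}\ge c^mm^{\gamma m}.$$
Together with the bound on the probability of the event, this proves \eqref{gevlow}.\qed

\section{Proof of Proposition \ref{loc}}\label{sec:loc}

In this section $\al<1$.

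\subsection{Fractional moments}
For $0<|a|<1$ and $x=|x|e^{i\theta}\ne0$ with $\theta\in[0,\pi]$, put
$$h_a^+(x):=|x|^a\frac{\sin a(\pi-\theta)}{\sin a\pi},\qquad h_a^-(x):=|x|^a\frac{\sin a\theta}{\sin a\pi}.$$
A function $h$ that is harmonic on $\C^+$, continuous on $\overline{\C^+}\setminus\{0\}$ and positively homogeneous of degree $a$ equals $h(1)h_a^++h(-1)h_a^-$. In particular $b_\pm(z)=\E h_\al^\pm(G(z))$. The angular factors in $h_a^\pm$ increase with $|a|$, because $u\cot u$ decreases on $(0,\pi)$.

Let $\beta<r<1-\beta$, and let $w=(w_+,w_-)$ be the positive right eigenvector of $M(z,r)$ with $w_++w_-=1$. Define
$$H:=w_+h^+_{r+\beta}+w_-h^-_{r+\beta}.$$
Then $c|x|^{r+\beta}\le H(x)\le C|x|^{r+\beta}$, locally uniformly in $z\in\overline{\C^+}$.

\begin{lem}\label{transfer}
For $x\in\overline{\C^+}\setminus\{0\}$,
\begin{equation}\label{tr}
\beta\int_0^\infty\E H\Big(\frac{-1}{\zeta(z)+\xi x}\Big)\xi^{r-\beta-1}\ud\xi\le\Lambda(z,r)\,|x|^{-2r}H(x),
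\end{equation}
with equality for real $x$. Consequently, for any function $N\ge0$ of the tree,
\begin{equation}\label{tr2}
\E\Big[H(G)\sum_k(\xi_k|G_k|^2N_k)^r\Big]\le\Lambda(z,r)\,\E[H(G)N^r].
\end{equation}
\end{lem}

\begin{proof}
For deterministic $\zeta,x\in\overline{\C^+}\setminus\{0\}$, let
$$\Theta(\zeta,x)=\beta\int_0^\infty H\Big(\frac{-1}{\zeta+\xi x}\Big)\xi^{r-\beta-1}\ud\xi .$$
This function is finite and continuous because $\beta<r<1-\beta$. It is harmonic in each variable, homogeneous of degree $\beta-r$ in $x$, and homogeneous of degree $\al$ in $-1/\zeta$. Hence
$$\Theta(\zeta,x)=\sum_{\sigma,\tau=\pm1}\Theta(-\tau,\sigma)\,h^\sigma_{\beta-r}(x)\,h^\tau_\al(-1/\zeta).$$
The coefficients are beta integrals:
$$\Theta(-\sigma,\sigma)=\beta(w_\sigma B_0+w_{-\sigma}B_2),\qquad\Theta(\sigma,\sigma)=\beta w_{-\sigma}B_1 .$$
So the left side of \eqref{tr} equals $\sum_\sigma(Mw)_\sigma h^\sigma_{\beta-r}(x)$, and this computation is valid for any vector $w$. Now $Mw=\Lambda w$, and $h^\sigma_{\beta-r}(x)\le|x|^{-2r}h^\sigma_{\beta+r}(x)$ with equality on the real line. This proves \eqref{tr}. The Mecke formula \eqref{mecke} then gives \eqref{tr2}.
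\end{proof}

For $z\in\overline{\C^+}$, put $D(z):=1+\int|e-z|^{-2}\nu(\ud e)$. For $z=E+i\eta\in\C^+$,
\begin{equation}\label{recD}
D=\frac{\Im\zeta}\eta,\qquad|G|^2D=\int\frac{\mu(\ud\lam)}{|\lam-z|^2},\qquad D=1+\sum_k\xi_k|G_k|^2D_k .
\end{equation}
Since $r<1$, \eqref{tr2} gives
$$\E[H(G)D^r]\le\E H(G)+\Lambda(z,r)\,\E[H(G)D^r].$$
The left side is finite because $D\le1/(\eta|G|)$, and $\E H(G)$ is locally bounded by Lemma \ref{bdry}. Let $I\subset\cL$ be a compact interval. By continuity of $\Lambda$, for $E\in I$ and small $\eta$,
\begin{equation}\label{moment}
\E\big[|G|^{r+\beta}D^r\big]\le C_r\qquad(\kappa_I/2<r<1-\kappa_I/2).
\end{equation}
Both $G$ and $\zeta$ are tight by Lemma \ref{bdry}, so $D$ is tight too. Therefore $\Im G=\eta|G|^2D\to0$ in probability, uniformly on $I$, and $y\to0$ by uniform integrability. As $\cL$ is open, $\cL\cap\cD=\emptyset$.

Fix $E\in I$. Since $D(E+i\eta)\uparrow D(E)$, tightness gives $D(E)<\infty$ almost surely. So $\zeta(E+i\eta)$ converges to the real number $\zeta(E)=E+\int(e-E)^{-1}\nu(\ud e)$, which has the density $p_E$ of Lemma \ref{real}. We put $G(E)=-1/\zeta(E)$. Then \eqref{rec} and the last two identities of \eqref{recD} hold at $z=E$. So do \eqref{moment}, by Fatou's lemma, and Lemma \ref{transfer}, with the same proof. From now on, $G$, $\zeta$ and $D$ are evaluated at $E$ unless stated otherwise.

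Let $|x|\le2$ and $0<\tau\le1$. By Lemma \ref{real}, $\p(|\zeta+u-x|\le\tau)\le C\tau(1+|u|)^{-1-\beta}$ for all real $u$. We insert this in the Mecke formula, with $u=\xi G'$, and integrate over $\xi$. For any $N\ge0$ we get
\begin{equation}\label{cond}
\E\Big[\one_{|\zeta-x|\le\tau}\sum_k(\xi_kG_k^2N_k)^r\Big]\le C\tau\,\E\big[|G|^{r+\beta}N^r\big].
\end{equation}
Take $N=D$ and $r=1/2$, and use \eqref{moment}. Then use the Markov inequality and the lower bound on $p_E$. For a large constant $K$, uniformly in $E\in I$, this gives
\begin{equation}\label{cond2}
\E\big[\one_{|\zeta-x|\le\tau}D^{1/2}\big]\le C\tau,\qquad\p\big(\tau/2\le|\zeta-x|\le\tau,\ D\le K\big)\ge c\tau .
\end{equation}

\subsection{Point spectrum and the upper bound}
By Fubini's theorem, almost surely $G(E+i0)$ is real for almost every $E\in\cL$. So $\mu$ is singular on $\cL$. Poltoratski's theorem (\cite{Pol}; see \cite[(5.4)]{PSZ}) states that, for the Stieltjes transform $G$ of any finite positive measure, $\frac1{2\tau}\one_{|\Re G(E+i0)|\ge1/\tau}\,\ud E$ converges in the weak-$*$ topology to the singular part of that measure as $\tau\downarrow0$. With Fatou's lemma, it gives for any random lower semicontinuous function $\Phi\ge0$
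\begin{equation}\label{pol}
\E\int_I\Phi\,\ud\mu\le\liminf_{\tau\downarrow0}\frac1{2\tau}\int_I\E\big[\one_{|\zeta(E)|\le\tau}\Phi(E)\big]\ud E .
\end{equation}
The endpoints of $I$ play no role, since $\E\mu$ has no atoms.

Take $\Phi=D^{1/2}$. By \eqref{cond2}, $D(\lam)<\infty$ for $\mu$-almost every $\lam\in I$. Since $\mu$ is singular there, we also have $\zeta(\lam+i0)=0$ for $\mu$-almost every $\lam\in I$. At such a point
$$\mu(\{\lam\})=\lim_{\eta\downarrow0}\frac{i\eta}{\zeta(\lam+i\eta)}=\frac1{D(\lam)}>0 .$$
Thus $\mu$ is purely atomic on $\cL$.

Now fix $r\in(\kappa_I/2,1/2)$ and define
\begin{equation}\label{defN}
N(E,\omega):=\int_{|e-E|<\omega}\frac{\nu(\ud e)}{(e-E)^2},\qquad\widetilde N(E,\omega):=\zeta(E)^2\int_{|\lam-E|<\omega}\frac{\mu(\ud\lam)}{(\lam-E)^2}.
\end{equation}
Then $N=\sum_k\xi_kG_k^2\widetilde N_k$ and $\widetilde N\le D$, and $N$ is lower semicontinuous in $E$. By Lemma \ref{window}(a), the integrand in $Q_I(\omega)$ is at most $\min(1,N(\lam,2\omega))\le N(\lam,2\omega)^r$. So \eqref{pol} and \eqref{cond} give
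\begin{equation}\label{QV}
Q_I(\omega)\le C\sup_{E\in I}V_E(2\omega),\qquad V_E(\omega):=\E\big[H(G)\widetilde N(E,\omega)^r\big].
\end{equation}
Fix $\eps>0$ with $(1+\eps)\max_I\Lambda(\cdot,r)<1$. By Lemma \ref{window}(b),
\begin{align*}
\widetilde N(E,\omega)^r&\le(1+\eps)^{2r}N(E,(1+\eps)\omega)^r+D^r\,\one_{\omega D|G|>\eps^2/(1+\eps)^2}\\
&\le(1+\eps)^{2r}N(E,(1+\eps)\omega)^r+C\omega^{1-2r}|G|^{1-2r}D^{1-r}.
\end{align*}
Multiply by $H(G)$ and take expectations. Use \eqref{tr2} for the first term, and \eqref{moment} with exponent $1-r$ for the second. This gives
$$V_E(\omega)\le(1+\eps)^{2r}\Lambda(E,r)\,V_E((1+\eps)\omega)+C\omega^{1-2r}.$$
Since $V_E$ is bounded by \eqref{moment}, the number $V^*=\sup_{\omega\ge\omega_0}\omega^{2r-1}V_E(\omega)$ is finite for every $\omega_0>0$. The last inequality gives $V^*\le(1+\eps)\Lambda(E,r)V^*+C$, so $V^*\le C$ uniformly in $\omega_0$ and $E$. By \eqref{QV},
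\begin{equation}\label{Qup}
Q_I(\omega)\le C_r\,\omega^{1-2r}\qquad(\omega>0,\ \kappa_I/2<r<1/2).
\end{equation}

\subsection{Construction of resonant pairs}

\begin{lem}\label{reson}
Let $E\in\cL$ and $\eps>0$. As $\eta\downarrow0$, the event
$$\mathcal E(E,\eta):=\big\{|\zeta(E)|\le\eta,\quad D(E)\le\eta^{-\eps},\quad\nu[E-\eta,E+\eta]\ge\eta^{2+3\eps}\big\}$$
has probability at least $\eta^{2-\kappa(E)+\eps+o(1)}$.
\end{lem}

\begin{proof}
\emph{Step 1: decomposition along a path.} Let $v_0,\dots,v_L$ be a path descending from the root. In this proof the index $j$ refers to positions along the path. Let $\xi_j$ be the weight of the edge $v_{j-1}v_j$, and $\delta_j$ the basis vector at $v_j$. Removing the edges of the path leaves $L+1$ trees, rooted at the $v_j$. Let $(\zeta_j,D_j)$ be their values of $(\zeta,D)$. By $L$ applications of \eqref{mecke}, the expectation of a sum over all paths is an integral for the measure
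$$\mathbb M:=\prod_{j=1}^L\beta\xi_j^{-\beta-1}\ud\xi_j\ \prod_{j=0}^L\p(\ud\zeta_j,\ud D_j).$$

Let $g_j$ be $-\zeta_j$ times the resolvent at $E$ of the $j$th tree, applied to $\delta_j$. By \eqref{recD} this vector is well defined, $g_j(v_j)=1$ and $\|g_j\|^2=D_j$. Set $\Gamma_1=-1/\zeta_1$, $t_1=1$, and
$$\Gamma_j=\frac{-1}{\zeta_j+\xi_j\Gamma_{j-1}},\qquad t_j=-\sqrt{\xi_j}\,\Gamma_{j-1}t_{j-1}\qquad(2\le j\le L),$$
$$\psi_i=\sum_{j=1}^i\frac{t_i}{t_j}\,g_j,\qquad u=\sum_{i=1}^Lt_i\Gamma_i\psi_i .$$
Let $T$ be the operator of the whole subtree of $v_1$. By induction, $(T-E)\psi_i=\Gamma_i^{-1}\delta_i+\sqrt{\xi_{i+1}}\,\delta_{i+1}$, the last term being absent for $i=L$. Hence
\begin{equation}\label{quasi}
(T-E)\psi_L=\Gamma_L^{-1}\delta_L,\qquad(T-E)u=\delta_1 .
\end{equation}
The second equation is a tridiagonal system for the values $u(v_j)$, with determinant $\prod_j\Gamma_j^{-1}\neq0$. Let $G_v$ denote the function $G$ of the subtree of a vertex $v$. By \eqref{rec}, the numbers $G_{v_1}\prod_{l=2}^j(-\sqrt{\xi_l}\,G_{v_l})$ solve the same system, so they equal $u(v_j)$. With \eqref{recD}, this gives
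\begin{equation}\label{pathid}
\zeta=\zeta_0+\xi_1u(v_1),\qquad D=D_0+\xi_1\|u\|^2,\qquad\prod_{j=1}^L\xi_jG_{v_j}^2=\xi_1(t_L\Gamma_L)^2 .
\end{equation}
By \eqref{recD} again, the sum of the last product over all paths of length $L$ is at most $D$.

\medskip\noindent\emph{Step 2: a tilted chain.} Take $r=\kappa(E)/2$, so that $\Lambda(E,r)=1$. By the equality case of \eqref{tr},
$$(\xi_j\Gamma_{j-1}^2)^r\,\frac{H(\Gamma_j)}{H(\Gamma_{j-1})}\ \beta\xi_j^{-\beta-1}\ud\xi_j\ \p(\ud\zeta_j,\ud D_j)$$
is a probability kernel. Starting from the law of $(\zeta_1,D_1)$, it defines a law $\widetilde\p$ on infinite sequences. Put $x_j=\xi_j\Gamma_{j-1}$. Given the past, the law of $(x_j,\zeta_j,D_j)$ depends only on the sign $\sigma$ of $\Gamma_{j-1}$, and equals
\begin{equation}\label{kernel}
w_\sigma^{-1}\,\one_{\sigma x>0}\,\beta|x|^{r-\beta-1}H\Big(\frac{-1}{\zeta+x}\Big)\ud x\ \p(\ud\zeta,\ud D).
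\end{equation}
The proof of Lemma \ref{transfer} shows that
\begin{equation}\label{Mint}
M_{\sigma\sigma'}=\beta\int_{\sigma x>0}|x|^{r-\beta-1}\,\E\big[|\zeta+x|^{-r-\beta}\one_{\sigma'(\zeta+x)<0}\big]\ud x .
\end{equation}
So the signs form an irreducible Markov chain with transition probabilities $M_{\sigma\sigma'}w_{\sigma'}/w_\sigma$.

Under \eqref{kernel}, the variables $|x_j|^{\pm1}$, $|\Gamma_j|^{\pm1}$ and $D_j$ have finite moments of some positive order. Indeed, for small $|a|$ and $|a'|$,
$$\int_\R|x|^{r-\beta-1+a}|\zeta+x|^{-r-\beta+a'}\ud x=C|G|^{\al-a-a'},$$
which is integrable. Also $\E[|G|^\al D^{|a|}]<\infty$ by \eqref{moment} and H\"older's inequality.

Now $t_i^2=\prod_{j=2}^i|x_j\Gamma_{j-1}|$, and differentiating \eqref{Mint} in $r$ inserts the factor $\log|x/(\zeta+x)|$. The stationary mean of $\log|x_j\Gamma_j|$ is therefore $\partial_r\Lambda(E,r)$. Put $\chi=-\frac12\partial_r\Lambda(E,r)>0$. By the law of large numbers and the Borel--Cantelli lemma, $\widetilde\p$-almost surely
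$$\log|t_j|=-\chi j+o(j),\qquad\log|\Gamma_j|=o(j),\qquad\log D_j=o(j).$$

Choose $L=\lfloor\chi^{-1}\log(1/\eta)\rfloor$. Below, $o(1)$ denotes quantities bounded by a deterministic function of $\eta$ that tends to zero. With $\widetilde\p$-probability at least $1/2$,
\begin{equation}\label{good}
|t_{L-1}|=\eta^{1+o(1)},\qquad|t_i/t_j|,\ |\Gamma_j|^{\pm1},\ D_j\le\eta^{-o(1)}\quad(1\le j\le i<L).
\end{equation}
On the variables involved, $\widetilde\p$ has density $|t_{L-1}|^{2r}H(\Gamma_{L-1})/H(\Gamma_1)$ with respect to the corresponding factors of $\mathbb M$. So the set \eqref{good} has mass at least $\eta^{-\kappa(E)+o(1)}$ for these factors.

\medskip\noindent\emph{Step 3: tuning both ends.} Call a path \emph{good} if it satisfies \eqref{good} and
\begin{gather*}
|x_L|\in[1,2],\qquad\tfrac12\eta^{1+\eps}\le|\zeta_L+x_L|\le\eta^{1+\eps},\qquad D_L\le K,\\
\xi_1\in[\eta^{2\eps},2\eta^{2\eps}],\qquad|\zeta_0+\xi_1u(v_1)|\le\eta,\qquad D_0\le K .
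\end{gather*}
Write $u=u'+t_L\Gamma_L\psi_L$. By \eqref{good} and the first line,
$$|t_L|=\eta^{1+o(1)},\qquad|\Gamma_L|=\eta^{-1-\eps+o(1)},\qquad\|\psi_L\|+\|u'\|\le\eta^{-o(1)},\qquad\|u\|\le\eta^{-\eps-o(1)} .$$
In particular $|\xi_1u(v_1)|\le1$. The conditions on $x_L$ and $\xi_1$ each have mass at least $\eta^{o(1)}$. Applying \eqref{cond2} at $v_L$ and at $v_0$, we find that the expected number of good paths is at least
$$\eta^{-\kappa(E)+o(1)}\cdot\eta^{1+\eps}\cdot\eta .$$
If a path is good, \eqref{pathid} gives $|\zeta|\le\eta$, $D\le\eta^{-o(1)}$ and $\prod_j\xi_jG_{v_j}^2=\eta^{o(1)}$. By the last sentence of Step 1, a tree contains at most $\eta^{-o(1)}$ good paths. So a good path exists with probability at least $\eta^{2-\kappa(E)+\eps+o(1)}$.

It remains to bound $\nu$ from below when there is a good path. Let $\Pi$ be the spectral projection of $T$ on $[E-\eta,E+\eta]$, and $\Pi^\perp=1-\Pi$. By \eqref{quasi}, $\|\Pi^\perp\psi_L\|\le1/(\eta|\Gamma_L|)$, and
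$$|\langle\delta_1,\Pi^\perp\psi_L\rangle|=\frac{|\langle\Pi^\perp u,\delta_L\rangle|}{|\Gamma_L|}\le\frac{\|u'\|+|t_L|/\eta}{|\Gamma_L|}\le\eta^{1+\eps-o(1)} .$$
Since $\langle\delta_1,\psi_L\rangle=t_L$, we get $\|\Pi\delta_1\|\ge|t_L|/(2\|\psi_L\|)$. Hence $\nu[E-\eta,E+\eta]\ge\xi_1\|\Pi\delta_1\|^2\ge\eta^{2+2\eps+o(1)}$.
\end{proof}

\subsection{The lower bound}
Fix a small $\eps>0$. Let $I'$ be a compact interval in the interior of $I$ on which $\kappa\ge\kappa_I-\eps$. For $z=E+i\eta$, let $\Delta(z)$ be the quantity of Lemma \ref{defect}. On $\mathcal E(E,\eta)$ we have $|\zeta(z)|\le|\zeta(E)|+\eta D(E)\le2\eta^{1-\eps}$, so that lemma gives $\Delta(z)\ge\eta^{-4+7\eps}/16$. By Lemma \ref{reson} and Fatou's lemma, for small $\eta$,
\begin{equation}\label{low1}
\eta^3\int_{I'}\E\Delta(E+i\eta)\,\ud E\ge\eta^{1-\kappa_I+10\eps}.
\end{equation}

To compare the left side with $Q_I$, consider the kernel
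$$\int_{I'}\frac{\eta^5(\lam-\lam')^2}{|\lam-z|^4|\lam'-z|^4}\,\ud E .$$
It vanishes for $\lam=\lam'$. It is at most $C\min(1,\eta^2/(\lam-\lam')^2)$, since one of $|\lam-z|$ and $|\lam'-z|$ is at least $c(\eta+|\lam-\lam'|)$. For $\lam\notin I$ it is at most $C\eta^2$, since $(\lam-\lam')^2\le2|\lam-z|^2+2|\lam'-z|^2$ and $|\lam-z|\ge c$. By \eqref{Qup}, for any $\omega>0$ the left side of \eqref{low1} is therefore at most
$$C\eta^2+CQ_I(\omega)+C\sum_{j\ge0}\Big(\frac\eta{2^j\omega}\Big)^2Q_I(2^{j+1}\omega)\le C\eta^2+CQ_I(\omega)+C\Big(\frac\eta\omega\Big)^2\omega^{1-\kappa_I-\eps}.$$
Take $\eta=\omega^{1+12\eps}$. The last term is $C\omega^{1-\kappa_I+23\eps}$, while the right side of \eqref{low1} is at least $\omega^{1-\kappa_I+22\eps}$. So $Q_I(\omega)\ge c\,\omega^{1-\kappa_I+22\eps}$ for small $\omega$. Together with \eqref{Qup}, this proves the proposition.\qed

\section{Proof of Proposition \ref{phases}}\label{sec:phases}

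We already know that $\cD$ is open. Since the tree is bipartite, $\mu$ is symmetric and $G(i\eta)$ is purely imaginary. In the notation of Lemma \ref{bdry}, $y(i\eta)=\varphi(i\eta)\to\varphi(0)\ne0$. So $0\in\cD$.

Let $\al\ge1$ and suppose that $E\notin\cD$. Split the children of the root into two groups by independent fair coins, so that $\zeta(z)=z+\Sigma_1+\Sigma_2$ with $\Sigma_1,\Sigma_2$ i.i.d. The event $\mathcal A=\{\Im\Sigma_1\ge y(z)^{1/\beta}\}$ has a positive probability that does not depend on $z$. Since $y(z)=\E[(\Im\zeta)^\beta|\zeta|^{-\al}]$, we have
$$\E\big[\one_{\mathcal A}\,|z+\Sigma_1+\Sigma_2|^{-\al}\big]\le1 .$$
Let $z\to E$ along a sequence for which $(\one_{\mathcal A},\Sigma_1,\Sigma_2)$ converges in law. By Lemma \ref{real} and scaling, the limits of $\Sigma_1$ and $\Sigma_2$ are real, and the second has a positive continuous density. It is also independent of the other two coordinates. As $\al\ge1$, Fatou's lemma shows that the expectation above tends to infinity, a contradiction.

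Let $\al<1$. The set $\cL$ is open by continuity of $\Lambda$. It is disjoint from $\cD$ by Proposition \ref{loc}, and it contains all large $|E|$ because $b_\pm(E)\to0$ by Lemma \ref{bdry}. Put
$$\ell=\pi^{-1}\Gamma(\al)(b_+e^{-i\pi\al/2}+b_-e^{i\pi\al/2}),\qquad t_\al=\sin\frac{\pi\al}2,\qquad K_\al=\frac\al2\,\Gamma\Big(\frac{1-\al}2\Big)^2 .$$
By the reflection formula, the characteristic polynomial of $M(E,1/2)$ is
$$x^2-2t_\al K_\al(\Re\ell)\,x+K_\al^2(t_\al^2-1)|\ell|^2 .$$
For $E\notin\cD$, the numbers $b_\pm(E)$ are the moments of order $\al$ of the positive and negative parts of the real limit of $G(E+i\eta)$. The polynomial is then the one whose largest root defines $\lam(E,\al)$ in \cite[(1.1)]{ABL}. It is proved there that if $\lam(E,\al)>1$, then $\Im G(E+i\eta)$ does not tend to zero in probability. Hence $\Lambda(E,1/2)\le1$ for $E\notin\cD$.\qed

\section{Appendix}

\subsection{Stable laws and boundary values}
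The Mecke formula for the children of the root reads, for $\Phi\ge0$,
\begin{equation}\label{mecke}
\E\sum_k\Phi(\xi_k,\cT_k,\cT\setminus\cT_k)=\beta\int_0^\infty\E\,\Phi(\xi,\cT',\cT)\,\xi^{-\beta-1}\ud\xi,
\end{equation}
where $\cT'$ is an independent copy of $\cT$. If $N$ is a function of the tree with $\Re N\ge0$ and $\E|N|^\beta<\infty$, then
\begin{equation}\label{laplace}
\E\exp\Big(-\sum_k\xi_kN_k\Big)=\exp\big(-\Gamma(1-\beta)\,\E N^\beta\big).
\end{equation}
In particular, for $N\ge0$ the sum $\sum_k\xi_kN_k$ has the law of $(\E N^\beta)^{1/\beta}S$, where $S:=\sum_k\xi_k$ is a positive $\beta$-stable variable. We use the classical estimates \cite{Zol}
\begin{equation}\label{stable}
\p(S>x)\le Cx^{-\beta}\quad(x>0),\qquad e^{-Cx^{-1/\gamma}}\le\p(S\le x)\le e^{-cx^{-1/\gamma}}\quad(0<x\le1).
\end{equation}

The next two lemmas are essentially known \cite{BDG,BCC,ABL}. We include their short proofs.

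\begin{lem}\label{bdry}
The function $\varphi(z):=\E(-iG(z))^\beta$ is bounded and extends continuously to $\overline{\C^+}$, with $\Re\varphi>0$. For every $a>0$,
\begin{equation}\label{Psi}
\E(-iG(z))^a=\Psi_a(z,\varphi(z)),\qquad\Psi_a(z,w):=\frac1{\Gamma(a)}\int_0^\infty t^{a-1}e^{itz-\Gamma(1-\beta)t^\beta w}\,\ud t .
\end{equation}
This function extends continuously to $\overline{\C^+}$ and is $O(|z|^{-a})$. In particular $\E\mu$ has a continuous density. For bounded $z$, the variable $\zeta(z)$ is tight, and $c\le\E|G(z)|^a\le C$ for each $a\in(0,1)$.
\end{lem}

\begin{proof}
Formula \eqref{Psi} follows from $(-iG)^a=\Gamma(a)^{-1}\int_0^\infty t^{a-1}e^{it\zeta}\ud t$ and \eqref{laplace}. For $a<1$ we have
\begin{equation}\label{cone}
\Re\,\E(-iG)^a\ge\cos(\pi a/2)\,\E|G|^a .
\end{equation}
With $a=\beta$, this gives $|\varphi|\le C/\Re\varphi\le C/|\varphi|$. So $\varphi$ and $\E|G|^\beta$ are bounded. Hence $\sum_k\xi_k|G_k|$ is tight. For bounded $z$, so is $\zeta$, and then $\E|G|^a\ge c$ and $\Re\varphi\ge c$.

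The cluster set of $\varphi$ at a point $E\in\R$ is connected. It consists of zeros of $w\mapsto w-\Psi_\beta(E,w)$, which is analytic and not identically zero on $\{\Re w>0\}$. It is therefore a single point, which proves the continuity of $\varphi$ up to $\R$. The continuity of \eqref{Psi} follows, and \eqref{cone} gives the upper bound on $\E|G|^a$.

Finally, $|\arg\varphi|\le\pi\beta/2$. So we can rotate the ray of integration in \eqref{Psi} by a small fixed angle, with the sign of $\Re z$. This gives the bound $O(|z|^{-a})$.
\end{proof}

\begin{lem}\label{real}
If $E\notin\cD$, then $\zeta(z)$ converges in law as $z\to E$ to a real variable with a continuous density $p_E$. Uniformly for $E$ in compact subsets of $\R\setminus\cD$,
$$c(1+|x|)^{-1-\beta}\le p_E(x)\le C(1+|x|)^{-1-\beta}.$$
The density of $\E\mu$ at $E$ is $p_E(0)$.
\end{lem}

\begin{proof}
The variable $\Im(\zeta-z)$ has the law of $y(z)^{1/\beta}S$, so it tends to zero in probability. For $t\ge0$,
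$$\E e^{it\zeta(z)}\longrightarrow\exp\big(itE-\Gamma(1-\beta)t^\beta\varphi(E)\big).$$
So $\zeta(z)$ converges in law to a real, nondegenerate stable variable $\zeta$. By uniform integrability, $\varphi(E)=a_+e^{-i\pi\beta/2}+a_-e^{i\pi\beta/2}$ with $a_\pm=\E(-1/\zeta)_\pm^\beta$. Thus $\zeta$ has the law of $E+a_+^{1/\beta}S-a_-^{1/\beta}S'$, with $S'$ an independent copy of $S$.

If $a_-$ were zero, then $\zeta$ would be positive with positive probability, which would force $a_->0$. The same argument applies to $a_+$. So $a_\pm$ are positive, and they are continuous in $E$. The bounds on $p_E$ are then the classical ones for two-sided stable densities \cite{Zol}. By Fourier inversion, $\pi^{-1}\Re\Psi_1(E,\varphi(E))=p_E(0)$, and the left side is the density of $\E\mu$.
\end{proof}

\subsection{Two lemmas on Stieltjes transforms}
Here $\nu$ is any finite positive measure on $\R$, $\zeta(z)=z+\int(e-z)^{-1}\nu(\ud e)$, and $\mu$ is the probability measure with Stieltjes transform $G=-1/\zeta$. We define $D$ as in Section \ref{sec:loc}, and $N,\widetilde N$ by \eqref{defN}.

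\begin{lem}\label{window}
Let $E\in\R$ with $D(E)<\infty$, and let $\omega,\eps>0$.

{\rm(a)} If $\zeta(E)=0$, then $\mu\{\lam:0<|\lam-E|\le\omega\}\le N(E,(1+\eps)\omega)$.

{\rm(b)} If $\omega D(E)\le\eps^2(1+\eps)^{-2}|\zeta(E)|$, then $\widetilde N(E,\omega)\le(1+\eps)^2N(E,(1+\eps)\omega)$.
\end{lem}

\begin{proof}
On $\C\oplus L^2(\nu)$, consider the self-adjoint operator $T(c,\phi)=(\int\phi\,\ud\nu,\ c+e\phi(e))$. By the Schur formula, its spectral measure at $e_0=(1,0)$ is $\mu$. The vector $g=(1,-(e-E)^{-1})$ satisfies $(T-E)g=-\zeta(E)e_0$. Let $\Pi$ be the spectral projection of $T$ on $\{0<|\lam-E|\le\omega\}$.

Let $\mathcal F$ be the space of pairs $(c,\phi)$ with $\phi$ supported in $\{|e-E|\ge(1+\eps)\omega\}$. Write $g=g'+g''$ with $g'\in\mathcal F$ and $g''\perp\mathcal F$, so that $\|g''\|^2=N(E,(1+\eps)\omega)$. The operator $R(c,\phi)=(0,\phi/(e-E))$ maps $\mathcal F$ into itself and has norm at most $1/((1+\eps)\omega)$. For $x\in\mathcal F$,
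$$x=(T-E)Rx+\langle g,x\rangle e_0 .$$
Apply $\Pi$ and iterate. Since $\|(T-E)\Pi\|\le\omega$, we get
$$\Pi g'=\sum_{j\ge0}\langle g,R^jg'\rangle(T-E)^j\Pi e_0=\Xi(T)\Pi e_0,\qquad\Xi(\lam):=1+\int_{|e-E|\ge(1+\eps)\omega}\frac{\nu(\ud e)}{(e-E)(e-\lam)} .$$
For $|\lam-E|\le\omega$ we have $1\le\Xi(\lam)\le D(E)(1+\eps)/\eps$.

In case (a), $\Pi g=0$. So $\|\Pi e_0\|\le\|\Pi g'\|=\|\Pi g''\|\le\|g''\|$, which is the claim.

In case (b), $\widetilde N(E,\omega)\le\|\Pi g\|^2$ and $\|\Pi e_0\|\le\omega\|\Pi g\|/|\zeta(E)|$. Hence
$$\|\Pi g\|\le\|g''\|+\frac{1+\eps}\eps\,\frac{\omega D(E)}{|\zeta(E)|}\,\|\Pi g\|\le\|g''\|+\frac\eps{1+\eps}\|\Pi g\|,$$
so that $\|\Pi g\|\le(1+\eps)\|g''\|$.
\end{proof}

\begin{lem}\label{defect}
For $z=E+i\eta\in\C^+$,
$$\Delta(z):=2\eta^2\iint\frac{(\lam-\lam')^2\,\mu(\ud\lam)\mu(\ud\lam')}{|\lam-z|^4|\lam'-z|^4}\ \ge\ \frac{\nu[E-\eta,E+\eta]}{\eta^2|\zeta(z)|^4}.$$
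\end{lem}

\begin{proof}
We use the identity $|Z|^{-2}-\Re Z^{-2}=2(\Im Z)^2/|Z|^4$. With $Z=(\lam-z)(\lam'-\bar z)$, it gives
$$\Delta=(\Im G/\eta)^2-|G'|^2=|\zeta|^{-4}\big(D(z)^2-|\zeta'|^2\big).$$
Now $D(z)=1+\int|e-z|^{-2}\ud\nu$ and $\zeta'=1+\int(e-z)^{-2}\ud\nu$. Expand the squares, drop the quadratic terms in $\nu$, whose difference is nonnegative, and use the identity with $Z=e-z$:
$$D(z)^2-|\zeta'|^2\ge4\eta^2\int\frac{\nu(\ud e)}{|e-z|^4}\ge\frac{\nu[E-\eta,E+\eta]}{\eta^2}.$$
This proves the lemma.
\end{proof}

\end{document}
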